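# A proof that the localization length diverges at the band center of the two-dimensional random hopping model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the square-lattice Anderson model with independent random hopping and no on-site disorder. For every hopping distribution with a bounded density and finite variance, we prove that the transfer-matrix localization length of a strip of width $M$ at real energy $E$ is at least $\exp(c\sqrt{\ln\Lambda})$ when $\Lambda=\min\{M,\ln(1/|E|)\}$ is large. The infinite-size localization length therefore diverges as $E\to0$. We also show that a positive fraction of the Lyapunov exponents becomes small. The results hold at any disorder strength, for even and odd widths, and for open and periodic strips.

## 1. Introduction

Scaling theory [1] predicts that spinless electrons in a generic two-dimensional random medium are localized. Hopping disorder on a bipartite lattice is expected to be an exception at $E=0$, where the model has chiral symmetry [2]. Eilmes, Römer and Schreiber [3] computed the localization length $\xi$ near this energy. They fitted $\xi\propto|E|^{-\nu}$ with disorder-dependent $\nu$ between $0.2$ and $0.5$, except at their strongest disorder, where the fit failed. The calculations were later extended to smaller energies [4]. Field-theoretic and strong-disorder arguments predict a slower asymptotic growth, $\ln\xi\propto|\ln|E||^{1/2}$ [2,5] or $\ln\xi\propto|\ln|E||^{2/3}$ [6].

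We know of no proof in the literature that $\xi$ diverges. Chiral symmetry alone cannot imply it, because chiral models with staggered hopping have insulating phases [7]. Chiral wires with an odd number of channels are critical [8], and general arguments based on average lattice symmetries point to criticality in the plane [9]. Rigorous results on the localization length concern chains, strips of fixed width, and band edges [10]. They do not control the limit in which the width is sent to infinity before the energy is sent to zero.

We study the Hamiltonian

$$H=\sum_{\langle xy\rangle}t_{xy}\big(|x\rangle\langle y|+|y\rangle\langle x|\big)\tag{1}$$

on the square lattice. The $t_{xy}$ are real, independent and identically distributed, with a bounded density and $\mathbb E t^2<\infty$. This includes the box, Gaussian and logarithmic distributions of Ref. [3] for all parameter values, with no cutoff at small $|t|$.

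A strip of width $M$, with open or periodic transverse boundary conditions, has Lyapunov exponents $\pm\gamma_1,\dots,\pm\gamma_M$, where $\gamma_i\ge0$. Set

$$\lambda_M(E)=1/\min_i\gamma_i,\qquad \xi(E)=\liminf_{M\to\infty}\lambda_M(E),\qquad \Lambda=\min\{M,\ln(1/|E|)\}.$$

**Theorem.** *There are constants $C_*,h_*>0$, depending only on the hopping distribution, with the following property. If $0<h\le h_*$ and $\Lambda\ge\exp(C_*\ln^2h)$, then at least $M\exp(-C_*\ln^2h)$ of the exponents $\gamma_i$ are smaller than $h$. In particular, for large $\Lambda$,*

$$\lambda_M(E)\ge\exp\big(c\sqrt{\ln\Lambda}\big),\qquad c=C_*^{-1/2},\tag{2}$$

*and for small $E\ne0$,*

$$\xi(E)\ge\exp\Big(c\sqrt{\ln\ln(1/|E|)}\Big).\tag{3}$$

Section 2 relates the small exponents to the response of a zero-energy determinant to an imaginary vector potential [11]. Section 3 turns the odd-channel effect of Ref. [8] into a local statement: a square fails to be insulating with probability bounded away from zero. Section 4 shows that a weak response would make nearly all squares of some large region insulating, which is a contradiction.

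Several ideas come from elsewhere. The potentials of Section 4 are analogues of those in the dimer picture of Motrunich, Damle and Huse [6]. The use of concentration to obtain a convergence rate follows Alexander [12]. Lemma 6 combines an Imry–Ma fluctuation estimate [13] with a translation that exchanges the sublattices, a device used for matchings by Csikvári [14]. The choice of a scale at which a monotone quantity nearly stops decreasing is borrowed from quantitative homogenization [15].

Below, $C$ and $c$ are positive constants that depend only on the hopping distribution and may change from line to line.

## 2. Localization lengths at $E\neq0$ from determinants at $E=0$

**Lemma 1.** *Let $P\not\equiv0$ be a Laurent polynomial in $N$ hoppings, with all exponents in $[-4,4]$.*

*(a) If $|z_1|=\dots=|z_N|=1$, then $\mathbb E\ln|P|\ge\ln|P(z)|-CN$.*

*(b) For $|s|\le c$, we have $\mathbb E\exp[s(\ln|P|-\mathbb E\ln|P|)]\le e^{Cs^2N}$.*

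*Proof.* The ratio $|t-z|/\max(1,|z|)$ and its inverse have moments of order $1/2$ bounded uniformly in $z\in\mathbb C$. For the inverse at $|z|\ge2$, use

$$\mathbb P(|t-z|\le\eta|z|)\le C\min(\eta|z|,|z|^{-2})\le C\eta^{2/3}\qquad(\eta\le\tfrac12).$$

For $N=1$, factorize $P$. It follows that $\ln|P(t)|$ differs from the logarithm of the largest coefficient modulus by a variable with uniform exponential tails.

Applying this one variable at a time gives $\mathbb E\ln|P|\ge\ln|a|-CN$ for every coefficient $a$. There are at most $9^N$ coefficients, so (a) follows. By Jensen's inequality, the martingale differences of $\ln|P|$ also have uniformly bounded conditional exponential moments. This gives (b). ∎

Let $V_j$ be the hopping matrix within slice $j$, and let $W_j$ be the diagonal matrix of hoppings from slice $j$ to slice $j+1$. In the variables $(\psi_j,W_{j-1}\psi_{j-1})$, the transfer matrix is

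$$\mathcal T_n=D_nF_n\cdots D_1F_1,\qquad F_j=\begin{pmatrix}E-V_j&-1\\1&0\end{pmatrix},\qquad D_j=\begin{pmatrix}W_j^{-1}&0\\0&W_j\end{pmatrix}.$$

For $0\le h\le1$, define

$$g_n(h)=\tfrac12\mathbb E\ln\det(e^{2hn}+\mathcal T_n^\top\mathcal T_n),\qquad d_n(h)=\mathbb E\ln|\det(\mathcal T_n-e^{hn})|.$$

Then $g_n/n$ converges to $\Gamma(h)=Mh+\sum_i\max(h,\gamma_i)$, so

$$\Gamma(h)-\Gamma(0)-Mh=\sum_i(h-\gamma_i)_+.\tag{4}$$

**Lemma 2.** *If $n\ge2$ is a power of two, then $|g_n-n\Gamma|+|d_n-n\Gamma|\le CM\sqrt n$.*

*Proof.* Put $z=e^{2hn}$. We use the expansion

$$\det(z+Y^\top X)=\sum_kz^{2M-k}\langle\wedge^kY,\wedge^kX\rangle_{\rm HS}.\tag{5}$$

Submultiplicativity and the Cauchy–Schwarz inequality give $g_{2n}\le2g_n$ and $d_{2n}\le g_{2n}+CM$.

For a reverse bound, write $\mathcal T_{2n}=D_{2n}X'D_nX$ with $X=F_nD_{n-1}\cdots D_1F_1$. Let $\sigma=\operatorname{diag}(1,-1)$. Since $\sigma F_j\sigma=F_j^\top$, the matrix $Y=(\sigma X'\sigma)^\top$ is an independent copy of $X$. Apply Lemma 1(a) to the $2M$ hoppings in $D_n$ and $D_{2n}$, setting each equal to the imaginary unit. Both matrices become $-i\sigma$, and so

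$$d_{2n}\ge\mathbb E\ln|\det(z+Y^\top X)|-CM.$$

By (5), this determinant is an inner product $\langle\alpha,\beta\rangle$ of independent, identically distributed vectors of dimension at most $16^M$. Moreover $\mathbb E\ln\|\alpha\|\ge g_n-CM$.

Let $Z=\ln(|\langle\alpha,\beta\rangle|/\|\alpha\|\|\beta\|)\le0$. The matrix $\Sigma=\mathbb E[\alpha\alpha^\top/\|\alpha\|^2]$ has trace one, so $\mathbb Ee^{2Z}=\operatorname{tr}\Sigma^2\ge16^{-M}$. Lemma 1(b) applies to $\langle\alpha,\beta\rangle$, $\|\alpha\|^2$ and $\|\beta\|^2$. With Hölder's inequality it gives

$$16^{-M}\le\mathbb Ee^{sZ}\le\exp(s\,\mathbb EZ+Cs^2Mn)\qquad(0<s\le c).$$

Taking $s=c/\sqrt n$, we obtain

$$2g_n-CM\sqrt n\le d_{2n}\le g_{2n}+CM\le2g_n+CM.$$

Divide by $2n$ and sum over successive doublings of $n$. ∎

Now take an $L\times L$ torus, where $L$ is a power of two. We write $a$ for even sites and $b$ for odd sites. Let $T_h$ be the matrix with entries $T_h(b,a)=t_{ab}e^{h(b_1-a_1)}$, where $b_1-a_1\in\{0,\pm1\}$ is the horizontal displacement along the bond.

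**Lemma 3.** *If $L$ is large, $M\ge L^2$ and $|E|\le e^{-L}$, then*

$$\frac1M\sum_i(h-\gamma_i)_+=\frac2{L^2}\,\mathbb E\ln\left|\frac{\det T_h}{\det T_0}\right|+O(L^{-1/4}).\tag{6}$$

*Proof.* We change the matrices $E-V_j$ one entry at a time. Changing entry $(y,y')$ by $\delta$ multiplies $\mathcal T_n$ on the right by $1+\delta vv'^\top$, where $v=(F_j\mathcal T_{j-1})^{-1}e_y$ and $v'=\mathcal T_{j-1}^\top e_{y'}$. At most one singular value of this factor exceeds one. By (5), applied to the change and to its reverse, $g_n$ changes by at most an expression of the form $\mathbb E\ln(1+|\delta|\|v\|\|v'\|)$.

Each of $\|v\|$ and $\|v'\|$ is bounded by a sum of at most $4^n$ products of independent factors $1$, $|E|$ or $|t|^{\pm1}$. Hence $\mathbb E(\|v\|\|v'\|)^{1/4}\le C^n$. Removing an entry $E$ therefore costs at most $C^n|E|^{1/4}$, and adding or removing a hopping costs at most $Cn$.

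In this way, set $E=0$ and turn the strip into $\lfloor M/L\rfloor$ periodic strips of width $L$ and fewer than $L$ isolated chains. The quantity $g_n$ is additive over these pieces, and each chain contributes $O(n)$. Thus $g_n/(Mn)$ differs from its value for a periodic strip of width $L$ at zero energy by at most

$$C^n|E|^{1/4}+Cn(1/L+L/M).$$

Choose $n$ comparable to $\sqrt L$. By Lemma 2, the corresponding values of $\Gamma/M$ differ by $O(L^{-1/4})$.

Let $H_h(x,y)=t_{xy}e^{h(x_1-y_1)}$ on the torus. Molinari's duality identity [16] states that

$$|\det H_h|=e^{-hL^2}\,|\det(\mathcal T_L-e^{hL})|\prod_{\text{horizontal bonds}}|t|.$$

Also $|\det H_h|=|\det T_h\det T_{-h}|$, and by reflection the two factors have the same distribution in modulus. Lemma 2 for $d_L$, together with (4), now gives (6). ∎

## 3. A parity obstruction at the band center

Let $p\in\mathbb R^2$. We call a lattice square $Q$ of side $R$ **$p$-insulating** if

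$$\big\|e^{-|p\cdot(x-z)|}\psi\big\|\le e^{|p|R/100}\,\big\|e^{-|p\cdot(x-z)|}H\psi\big\|\tag{7}$$

for every $z\in Q$ and every $\psi$ supported in $Q$. The norms are $\ell^2$ norms in $x$. This property depends only on the hoppings that touch $Q$.

**Lemma 4.** *There is an absolute constant $c_1>0$ such that, for large $R$ and $|p|\ge R^{-1/2}$, the probability that $Q$ is $p$-insulating is at most $1-c_1$.*

*Proof.* Let $p^\perp$ be $p$ rotated by a right angle, and put $\kappa=|p|$. Suppose that $Q$ is both $p$-insulating and $p^\perp$-insulating, and that its hoppings satisfy $|t|\le R^2$. We first show that every solution of $H\psi=0$ on $Q$ obeys

$$|\psi(z)|\le R^{-2}\max_Q|\psi|\tag{8}$$

for all $z$ in the concentric square of side $R/2$.

By (7) and the Riesz representation theorem, there are functions $G_1,G_2$ with $HG_i=\delta_z$ on $Q$ and

$$|G_1(x)|\le e^{\kappa R/100-|p\cdot(x-z)|},\qquad |G_2(x)|\le e^{\kappa R/100-|p^\perp\cdot(x-z)|}.$$

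Let $y$ lie within distance one of the circle $|y-z|=R/10$. We claim that $|G_1(y)|\le e^{-0.04\kappa R}$. This is immediate if $|p\cdot(y-z)|\ge0.07\kappa R$.

Otherwise $|p^\perp\cdot(y-z)|\ge0.07\kappa R$, and so $|G_2(y)|\le e^{-0.06\kappa R}$. Let $\chi$ be the indicator of the disc $|x-z|\le R/5$. Apply (7) to $\chi(G_1-G_2)$, with direction $p^\perp$ and center $y$. The function $H[\chi(G_1-G_2)]$ is supported at the rim of the disc, where

$$|p^\perp\cdot(x-y)|+|p^\perp\cdot(x-z)|\ge0.07\kappa R,$$

$$|p^\perp\cdot(x-y)|+|p\cdot(x-z)|\ge\kappa(|x-z|-|y-z|)\ge0.07\kappa R.$$

Therefore $|(G_1-G_2)(y)|\le CR^3e^{C\kappa-0.05\kappa R}$, which proves the claim. If $\chi'$ is the indicator of the disc of radius $R/10$, then $\psi(z)=\langle G_1,H(\chi'\psi)\rangle$. This gives (8).

Next consider the cylinder $\mathbb Z^2/(m,m)\mathbb Z$ with $m=2R+1$. Each ring $x_1-x_2=k$ has $m$ sites. Neighboring rings are coupled by cyclic bidiagonal matrices, which are almost surely invertible. The solutions of $H\psi=0$ supported on even rings therefore form a space of odd dimension $m$.

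For $i=0,1,2,3$, let $n_i(\psi)$ be the squared norm of $\psi$ on the rings $4Ri\le k<4R(i+1)$. The signatures of the quadratic forms $n_1-n_0$ and $n_2-n_3$ depend on disjoint sets of hoppings, so they are independent. The lattice reflection $k\mapsto8R-2-k$ exchanges $n_0$ and $n_1$. Since $m$ is odd, with probability at least $1/2$ the form $n_1-n_0$ is nonnegative on a subspace of dimension greater than $m/2$. The same holds for $n_2-n_3$.

With probability at least $1/4$, both subspaces exist and hence intersect nontrivially. There is then a nonzero solution with $\sum_in_i\le2(n_1+n_2)$. Its maximum over the four bands is at most $CR$ times its maximum over the middle two.

Cover the middle two bands by the central parts of $N_0$ squares of side $R$ that lie within the four bands, where $N_0$ is an absolute constant. On the event just described, (8) fails in one of these squares. By rotation invariance of the disorder,

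$$\tfrac14\le N_0\big[\,2\,\mathbb P(Q\text{ is not }p\text{-insulating})+CR^{-2}\big].\qquad∎$$

## 4. Divergence of the localization lengths

We fix a small $\varepsilon>0$, then a large $C_0$, and then take $h$ small. Let $L$ and $K$ be the least powers of two with

$$L\ge\exp(C_0\ln^2h),\qquad K\ge h^{-10},$$

and put $\ell=13\ln L=O(\ln^2h)$.

**Proposition.** $\ \mathbb E\ln|\det T_h/\det T_0|\ge L^{9/5}$.

The theorem follows with $C_*=3C_0$. Indeed, Lemma 3 then applies, the left side of (6) is at least $L^{-1/5}$, and each term of the sum is at most one.

For the rest of this section, suppose that the proposition is false. "With high probability" means with probability tending to one as $h\to0$. We work on the event that $L^{-3}\le|t|\le L^2$ on every bond of the torus, which has high probability.

We write $\langle\cdot\rangle$ for the average over the torus and $\nabla$ for the lattice gradient. We use two standard inequalities on a square of side $r$:

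- Poincaré: the mean deviation of $f$ from its mean is at most $Cr\operatorname{mean}|\nabla f|$.
- Morrey: the oscillation of $f$ is at most $Cr(\operatorname{mean}|\nabla f|^4)^{1/4}$.

### 4.1. Gauge potentials

A **potential of tilt** $\theta\in\{0,\pm h\}$ is a function $u:\mathbb Z^2\to\mathbb R$ such that $u-\theta x_1$ is $L$-periodic in both directions. It is **admissible** if $u(b)-u(a)\le\ell$ on every bond. Let $T[u]$ be the matrix on the torus with entries $t_{ab}e^{u(b)-u(a)}$, and define

$$\Theta(u)=\tfrac12\ln\det(1+T[u]^\top T[u]),\qquad \Phi(u)=\Theta(u)+\tfrac14\sum_{\langle ab\rangle}\big(u(a)-u(b)\big).$$

The matrix $T[u]$ is obtained by rescaling the rows and columns of $T_\theta$. In terms of its singular values $s_i$,

$$\Phi(u)=\ln|\det T_\theta|+\tfrac12\sum_i\ln(1+s_i^{-2}).\tag{9}$$

The **cost** of $u$ is

$$\Delta(u)=L^{-2}\big(\Phi(u)-\ln|\det T_0|\big).$$

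At zero tilt the cost is nonnegative, and it limits the number of small singular values of $T[u]$.

We need two elementary bounds. First,

$$\text{changing one entry of }T[u]\text{ by }\delta\text{ changes }\Theta\text{ by at most }\ln(1+|\delta|).\tag{10}$$

To see this, note that $e^\Theta$ is the volume spanned by the columns of $\binom1{T[u]}$. The change multiplies this matrix on the left by the identity plus a rank-one matrix of norm $|\delta|$.

Second, $\Theta\ge0$ and $\ln|\det T_0|\le C\ell L^2$, so a bound on the cost bounds the linear term of $\Phi$ from above. Consequently

$$\langle|\nabla u|\rangle\le C\ell\qquad\text{if }u\text{ is admissible and }\Delta(u)\le1.\tag{11}$$

**Lemma 5.** *With high probability, there is an admissible potential of tilt $h$ and cost at most $2L^{-1/5}$.*

*Proof.* Let $G=T_h^{-1}$ and fix an odd site $b_0$. Almost surely $G(a,b_0)\ne0$ for every $a$. This holds because the torus has a Hamiltonian cycle, so removing $a$ and $b_0$ leaves a graph with a perfect matching.

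As a function of one hopping $t=t_{a'b}$, the entry $G(a,b_0)$ is a ratio of affine functions. Its logarithmic derivative therefore exceeds $L^5$ in modulus with probability at most $CL^{-5}$. Since

$$t\,\partial_tG(a,b_0)=-G(a,b)T_h(b,a')G(a',b_0),$$

a union bound gives, with high probability,

$$|G(a,b)T_h(b,a')G(a',b_0)|\le L^7|G(a,b_0)|$$

for all sites $a$ and all bonds $a'b$.

Set $f(a)=|G(a,b_0)|$, $f(b)=L^{-10}\max_{a'}|T_h(b,a')|f(a')$, and $u=hx_1-\ln f$. The entries of $T[u]$ are at most $L^{10}$ in modulus, so $u$ is admissible. The entries of $T[u]^{-1}$ are at most $L^{-3}$ in modulus, so (9) gives $\Phi(u)\le\ln|\det T_h|+1$. By Lemma 1(b), the two log-determinants fluctuate by $O(L)$. The assumed failure of the proposition now bounds the cost. ∎

The next lemma shows that a potential can be approximately reversed, in the same sample, at little extra cost.

**Lemma 6.** *With high probability, the following holds for every power of two $\mu\le L^{1/5}$. Every admissible $u$ of tilt $\pm h$ with $\Delta(u)\le1$ has an admissible partner $u'$ of opposite tilt such that*

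$$\langle|u+u'|\rangle\le C\ell\mu,\qquad \Delta(u')\le\Delta(u)+\ell^2/\mu.$$

*Proof.* Normalize $u(0)=0$. By (11) and the Poincaré inequality, $\langle|u-v|\rangle\le C\ell\mu$ for some $v$ such that $v-\theta x_1$ is periodic, integer-valued, bounded by $L^3$, and constant on blocks of side $\mu$. There are at most $\exp(C\ell L^2/\mu^2)$ such functions $v$.

For fixed $v$, let $\Psi(v)$ be the minimum of $\Phi$ over admissible potentials of the same tilt within mean distance $C\ell\mu$ of $v$. This constraint set is not random, and we discard $v$ if it is empty. Condition each hopping on $|t|\le L^2$, which preserves independence. By (10), changing one hopping changes $\Psi(v)$ by at most $C\ell$.

Put $u^\dagger(x)=-u(x+e_1)$. If the hoppings are shifted in the same way, the map $u\mapsto u^\dagger$ transposes $T[u]$. It therefore preserves admissibility and $\Phi$. Hence $\Psi(v^\dagger)$ and $\Psi(v)$ have the same mean. McDiarmid's bounded-differences inequality [17] gives

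$$\mathbb P\big(\Psi(v^\dagger)-\Psi(v)>\ell^2L^2/\mu\big)\le\exp(-c\ell^2L^2/\mu^2).$$

Take a union bound over $v$ and $\mu$, and let $u'$ attain $\Psi(v^\dagger)$. Then $\langle|u'-u^\dagger|\rangle\le C\ell\mu$, while $\langle|u^\dagger+u|\rangle\le C\ell$ by (11). ∎

For admissible $u,u'$ of opposite tilts $\pm h$, write

$$\bar u=\tfrac12(u+u'),\qquad w=\tfrac12(u-u').$$

**Lemma 7.** *Let $\zeta=0$, or let $\zeta(s)=\operatorname{dist}(s-s_0,\Pi\mathbb Z)$ with $hL/\Pi$ a positive integer. Then $U_\pm=\bar u\pm\zeta(w)$ are admissible, have zero tilt, and satisfy*

$$\Delta(U_+)+\Delta(U_-)\le\Delta(u)+\Delta(u')+C\ell/L.$$

*Proof.* The first two assertions hold because $\zeta$ is 1-Lipschitz and $hL$-periodic. The linear terms of $\Phi$ agree on the two sides of the inequality. By (10), cutting the torus open to a square changes each $\Theta$ by $O(\ell L)$. On the square,

$$\Theta(u)=\tfrac12\ln\det\Big(\sum_xe^{2u(x)}v_xv_x^\top\Big)-\sum_au(a),$$

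where $v_a=\delta_a$ and $v_b=(t_{ab})_a$.

This function is unchanged when a constant is added to $u$, and it is convex by the Cauchy–Binet formula. Convexity settles the case $\zeta=0$. It also satisfies

$$\Theta(\max(u,u'))+\Theta(\min(u,u'))\le\Theta(u)+\Theta(u'),$$

because $\ln\det(X+Y)-\ln\det X$ decreases with $X>0$ when $Y\ge0$.

It follows that $\Theta(\bar u+w)+\Theta(\bar u-w)$ does not increase under any of the maps $w\mapsto w+s$, $w\mapsto-w$ and $w\mapsto|w|$. On a bounded interval, $\zeta$ is a finite composition of these maps, obtained by repeatedly folding the interval in half. ∎

Divide the torus into blocks of side $r$. We call a block **steep** for $u$ if the mean of $|\nabla u|$ on it exceeds $C_1\ell$, where $C_1$ is a sufficiently large constant.

**Lemma 8.** *On the event of Lemma 6, let $r\le L^{1/5}$ be a power of four. Let $u$ be admissible, with tilt $\pm h$ and $\Delta(u)\le r^{-1/2}$. Then the union $Z$ of its steep blocks satisfies*

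$$\langle|\nabla u|1_Z\rangle\le C\ell^2r^{-1/2}.$$

*Proof.* Take a partner with $\mu=\sqrt r$. Then $\langle|\bar u|\rangle\le C\ell\sqrt r$, and $\Delta(\bar u)\le C\ell^2r^{-1/2}$ by Lemma 7.

Choose $0\le\chi\le1$ equal to one on $Z$ and its neighbors, with $|\nabla\chi|\le C/r$ and support of size at most $C|Z|$. For $\hat u=(1-\chi)\bar u$, each bond satisfies

$$\hat u(b)-\hat u(a)=(1-\chi(a))\big(\bar u(b)-\bar u(a)\big)+O(|\bar u(b)|/r).$$

The potential $\hat u$ has zero tilt, so its cost is nonnegative. Applying (10) to each changed bond gives

$$0\le L^2\Delta(\bar u)+C\ell|Z|+\frac Cr\sum_x|\bar u(x)|-\frac14\sum_{\langle ab\rangle}\chi(a)\big(\ell+\bar u(a)-\bar u(b)\big).$$

By admissibility of $u$ and $u'$,

$$\ell+\bar u(a)-\bar u(b)\ge\tfrac12\big(\ell+u(a)-u(b)\big)\ge0.$$

Therefore $\sum_Z|\nabla u|\le C\ell|Z|+C\ell^2r^{-1/2}L^2$. Since $\sum_Z|\nabla u|\ge C_1\ell|Z|$, the first term on the right can be absorbed. ∎

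### 4.2. A scale on which the potentials are almost linear

Fix a sample for which Lemmas 5 and 6 hold. Let $r_j=K^{10j}$ for all $j\ge1$ with $r_j\le L^{1/5}$. Let $\mathcal S_j$ denote successive averaging over the squares $x+[0,r_i)^2$ for $i\le j$. Its kernel is supported in $[0,2r_j)^2$ and is bounded by $r_j^{-2}$. Also $\langle|\nabla\mathcal S_jf|\rangle\le C\langle|f|\rangle/r_j$ for periodic $f$.

Set $\varphi(p)=|p|^4$ for $|p|\le10C_1\ell$, and continue it with constant radial derivative beyond this disc. Then $\varphi$ is convex and $C\ell^3$-Lipschitz. Define

$$\rho_j=\sup\big\{\langle\varphi(\nabla\mathcal S_ju)\rangle:\ u\text{ admissible of tilt }\pm h,\ \Delta(u)\le K^2/r_j\big\}.$$

By Lemma 5, the set is not empty. Jensen's inequality and (11) give $h^4\le\rho_j\le C\ell^4$.

There are at least $cC_0\ln(1/h)$ indices $j$. If $C_0$ is large enough in terms of $\varepsilon$, one of them must satisfy $\rho_j\le(1+\varepsilon)\rho_{j+1}$. For this index, write

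$$r=r_j,\qquad R=Kr,\qquad r'=K^{10}r,\qquad \mathcal S=\mathcal S_j,\qquad \rho=\rho_{j+1}.$$

Choose $u$ in the set defining $\rho$ so that $p=\nabla\mathcal S_{j+1}u$ satisfies $\langle\varphi(p)\rangle\ge(1-\varepsilon)\rho$. Take its partner $u'$ with $\mu=r'/K$, and put $p'=\nabla\mathcal S_{j+1}u'$. Then

$$\Delta(u),\Delta(u')\le2K^{-7}/R,\qquad \langle|p+p'|\rangle\le C\ell/K.\tag{12}$$

In particular $\langle\varphi(p')\rangle\ge(1-2\varepsilon)\rho$, and both potentials belong to the set defining $\rho_j$.

The vector $p(x)$ is the mean of $\nabla\mathcal Su$ on $\Omega_x=x+[0,r')^2$, and similarly for $p'(x)$. Hence the Jensen gap

$$J(x)=\operatorname*{mean}_{\Omega_x}\big[\varphi(\nabla\mathcal Su)+\varphi(\nabla\mathcal Su')\big]-\varphi(p(x))-\varphi(p'(x))$$

is nonnegative and satisfies $\langle J\rangle\le5\varepsilon\rho$.

**Exceptional sites.** Choose $\Pi\in[\ell^2R,2\ell^2R]$ with $hL/\Pi$ an integer. Form the potentials $U_\pm$ of Lemma 7 for offsets $s_0\in[0,\Pi]$ spaced by $h^2R$. There are at most $C\ell^2h^{-2}$ of them, and each has cost at most $5K^{-7}/R$.

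Call a site **regular** if the square of side $8R$ centered on it has two properties:

1. It meets no steep $r$-block of $u$ or $u'$.
2. For each of these potentials $U$, all vectors supported in the square on the appropriate sublattice satisfy

$$\|T[U]\psi\|\ge e^{-h^2R}\|\psi\|,\qquad \|T[U]^\top\psi\|\ge e^{-h^2R}\|\psi\|.\tag{13}$$

By Lemma 8, the first property fails on a fraction at most $CK^2\ell^2r^{-1/2}$ of the sites.

By (9), $T[U]$ has at most $L^2\Delta(U)/(h^2R)$ singular values below $e^{-h^2R}$. Vectors that violate one of the inequalities (13) in separated squares are orthogonal and have orthogonal images. By the min–max principle, the second property therefore fails on a fraction at most $C\ell^2h^{-4}K^{-7}$ of the sites.

Thus the fraction $\eta(x)$ of nonregular sites in $\Omega_x$ satisfies $\langle\eta\rangle\le1/K$.

**Choice of a region.** The nonsteep blocks contribute at most $4C_1\ell$ to $|p|$. Lemma 8 then gives

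$$\langle\varphi(p)1_{|p|>8C_1\ell}\rangle\le C\ell^5r^{-1/2}=o(h^4).$$

By (12), $\sqrt K\,\langle|p+p'|+\eta\rangle=o(h^4)$ as well. Since $\rho\ge h^4$, comparing averages shows that some site $x$ satisfies

$$\varphi(p)1_{|p|\le8C_1\ell}\ \ge\ \frac{h^4}2+\frac J{50\varepsilon}+\sqrt K\,\big(|p+p'|+\eta\big).$$

Fix this site, and from now on write $p=p(x)$ and $p'=p'(x)$. We have

$$0.8h\le|p|\le8C_1\ell,\qquad |p+p'|+\eta\le h^4,\qquad J\le50\varepsilon|p|^4.$$

Tile $\Omega_x$ by $K^{18}$ squares $Q$ of side $R$, and let $3Q$ denote the concentric square of side $3R$. The expression

$$\varphi(q)-\varphi(p)-\nabla\varphi(p)\cdot(q-p)$$

is always nonnegative, and it is at least $c|q-p|^4$ when $|q|\le10C_1\ell$. If $Q$ contains a regular site, both $\nabla\mathcal Su$ and $\nabla\mathcal Su'$ obey this last bound throughout $3Q$.

By Markov's inequality, all but a fraction $C\sqrt\varepsilon$ of the squares $Q$ contain a regular site and satisfy

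$$\operatorname*{mean}_{3Q}\big(|\nabla\mathcal Su-p|^4+|\nabla\mathcal Su'-p'|^4\big)\le\sqrt\varepsilon\,|p|^4.$$

We call these squares **good**. For a good square, Morrey's inequality gives constants $k_1,k_2$ such that, for $y\in3Q$,

$$|\mathcal S\bar u(y)-k_1|+|\mathcal Sw(y)-p\cdot y-k_2|\le C(\varepsilon^{1/8}|p|+h^4)R.\tag{14}$$

### 4.3. Good squares are insulating

We first remove the smoothing in (14). Let $y$ lie in a good square or next to it. For one of our potentials $U=U_\pm$, set $m=\mathcal S\bar u(y)\pm\zeta(\mathcal Sw(y))$. We claim that

$$|U(y)-m|\le h^2R+C\ell r\le2h^2R.\tag{15}$$

No steep block is near $y$. On the square of side $6r$ around $y$, the mean of $|\nabla U|$ is therefore at most $C\ell$. By the Poincaré inequality for $u$ and $u'$, the mean of $|U-m|$ there is at most $C\ell r$.

Now average over concentric squares of half-side between $r$ and $2r$. For one such square $Y$, the two layers of sites on either side of its boundary satisfy $\sum|\nabla U|\le C\ell r$ and $\operatorname{mean}|U-m|\le C\ell r$. Hence $|U-m|\le C\ell r$ everywhere on these layers.

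Take a bond $ab$ that contains $y$. Solve $H\psi=0$ by the transfer-matrix recursion, starting from $\psi=\delta_a$ on two adjacent columns. This solution lives on even sites and has $\psi(a)=1$. It grows by a factor of at most $3L^5$ per column, so $|\psi|\le e^{C\ell r}$ on and near $Y$.

Apply the first inequality of (13) to $e^U1_Y\psi$. Its image under $T[U]$ is supported on the two boundary layers, so

$$U(a)\le m+h^2R+C\ell r.$$

The second inequality, applied in the same way with $e^{-U}$ and a solution on odd sites, gives

$$U(b)\ge m-h^2R-C\ell r.$$

Since $U(b)\le U(a)+\ell$, these two bounds prove (15).

Let $Q$ be good and let $z\in Q$. Choose the offset $s_0$ within $h^2R$ of $p\cdot z+k_2$ modulo $\Pi$. Because $|p|R\ll\Pi$, (14) and (15) give

$$U_\pm(y)=k_1\pm|p\cdot(y-z)|+O(\varepsilon^{1/8}|p|R+h^2R)$$

on $Q$ and its neighbors. This remains true after $p$ is rounded to the lattice $h^2\mathbb Z^2$.

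Use the first inequality of (13) with $U_-$ for the even part of a vector, and the second with $U_+$ for the odd part. For small $\varepsilon$ and $h$, the result is (7). Thus every good square is $p$-insulating.

Choose $\varepsilon$ so that also $C\sqrt\varepsilon\le c_1/8$. We have shown that, with high probability, there are $j$, $x$ and $p\in h^2\mathbb Z^2$, with $h/2\le|p|\le C\ell$, such that a fraction at least $1-c_1/8$ of the squares in $\Omega_x$ are $p$-insulating.

For fixed $j$, $x$ and $p$, take every second square in each direction. These $K^{18}/4$ squares depend on disjoint sets of hoppings, and a fraction at least $1-c_1/2$ of them would have to be $p$-insulating. Since $|p|\ge R^{-1/2}$, Lemma 4 and Hoeffding's inequality bound the probability of this by $\exp(-cK^{18})$.

There are at most $L^3=\exp(O(\ln^2h))$ choices of $(j,x,p)$, while $K\ge h^{-10}$. The total probability therefore tends to zero. This contradiction proves the proposition and the theorem. ∎

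## 5. Conclusions

The divergence of $\xi(E)$ inferred numerically in Ref. [3] holds for every hopping distribution with a bounded density and finite variance. This includes the logarithmic distribution with $w=10$, for which no exponent could be fitted. At $E=0$, the bound $\lambda_M\ge\exp(c\sqrt{\ln M})$ holds for both parities of $M$. Moreover, every interval around zero contains a fraction of the Lyapunov exponents that stays positive as $M\to\infty$. The divergence is therefore a bulk effect and cannot be attributed to a single edge or parity channel.

Our bound is one-sided, and it is far weaker than both the fitted power laws and the predictions of Refs. [2,5,6]. It does not decide between them. The square root in (2) arises because each step in Section 4.2 gains only a constant factor while increasing the length scale by a power of $1/h$. A sharper version of Lemma 6 would be the natural route to a faster rate.

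## References

[1] E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

[2] R. Gade and F. Wegner, Nucl. Phys. B **360**, 213 (1991); R. Gade, Nucl. Phys. B **398**, 499 (1993).

[3] A. Eilmes, R. A. Römer and M. Schreiber, arXiv:cond-mat/0007102.

[4] A. Eilmes and R. A. Römer, arXiv:cond-mat/0404089.

[5] M. Fabrizio and C. Castellani, Nucl. Phys. B **583**, 542 (2000).

[6] O. Motrunich, K. Damle and D. A. Huse, Phys. Rev. B **65**, 064206 (2002); C. Mudry, S. Ryu and A. Furusaki, Phys. Rev. B **67**, 064202 (2003).

[7] E. J. König, P. M. Ostrovsky, I. V. Protopopov and A. D. Mirlin, Phys. Rev. B **85**, 195130 (2012); J. F. Karcher, I. A. Gruzberg and A. D. Mirlin, Phys. Rev. B **107**, L020201 (2023).

[8] P. W. Brouwer, C. Mudry, B. D. Simons and A. Altland, Phys. Rev. Lett. **81**, 862 (1998).

[9] I. C. Fulga, B. van Heck, J. M. Edge and A. R. Akhmerov, Phys. Rev. B **89**, 155424 (2014); Y. Panahi, S. Sahu, N. Manjunath and C. Wang, arXiv:2602.02648.

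[10] D. Markovic and H. Schulz-Baldes, arXiv:2609.28688, and references therein; J. Shapiro, arXiv:2108.10978; F. Klopp and S. Nakamura, J. Math. Phys. **44**, 4975 (2003).

[11] N. Hatano and D. R. Nelson, Phys. Rev. Lett. **77**, 570 (1996).

[12] K. S. Alexander, Ann. Probab. **25**, 30 (1997). For related estimates on determinants of strips, see I. Binder, M. Goldstein and M. Voda, arXiv:1408.0538.

[13] Y. Imry and S.-k. Ma, Phys. Rev. Lett. **35**, 1399 (1975); M. Aizenman and J. Wehr, Commun. Math. Phys. **130**, 489 (1990).

[14] P. Csikvári, Israel J. Math. **215**, 99 (2016).

[15] S. N. Armstrong and C. K. Smart, Ann. Sci. Éc. Norm. Supér. **49**, 423 (2016).

[16] L. G. Molinari, arXiv:math-ph/9810008 and arXiv:0712.0681.

[17] C. McDiarmid, in *Surveys in Combinatorics* (Cambridge University Press, 1989), p. 148. If a function of $N$ independent variables changes by at most $b$ when one variable is changed, it exceeds its mean by $s$ with probability at most $\exp(-2s^2/(Nb^2))$.
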